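# Cover times of directed graphs, up to a universal constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that approximates the cover time of every finite irreducible Markov chain within a universal constant factor. In particular, it applies to every strongly connected weighted digraph. This removes the reversibility hypothesis from the approximation theorem of Ding, Lee and Peres. We also show that the expected cover time is exactly the value of an evasion game played on the matrix of hitting times. Consequently, larger hitting times always give a larger cover time.

## 1. Introduction

Consider an irreducible Markov chain on a set $V$ of $n$ states. Let $\tau_y$ and $\tau_A$ denote the hitting times of a state and of a set, and put

$$H(x,y)=E_x\tau_y,\qquad \kappa(x,y)=H(x,y)+H(y,x),\qquad \operatorname{cov}(U)=\max_{x\in U}E_x\max_{y\in U}\tau_y .$$

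The cover time is $t_{\rm cov}=\operatorname{cov}(V)$. Balls $B(x,r)$ and diameters refer to the commute metric $\kappa$.

### Previous results

Matthews [10] proved that $\max H\le t_{\rm cov}\le(1+\log n)\max H$. Aldous and Fill [2] asked whether the cover time of a graph can be approximated within a constant factor in deterministic polynomial time. Exact computation is #P-hard [1].

For reversible chains, Kahn, Kim, Lovász and Vu [7] achieved a factor $O((\log\log n)^2)$. Ding, Lee and Peres [3] achieved a constant factor by proving $t_{\rm cov}\asymp\gamma_2(V,\sqrt\kappa)^2$, where $\gamma_2$ is Talagrand's functional.

Without reversibility, Lehec [8] proved $t_{\rm cov}\le C\gamma_2(V,\sqrt\kappa)^2$, and [4] gives an upper bound by symmetrization. Sugiyama and Sato [11] defined Kron reduction and effective resistance for digraphs. They estimated the cover time of weight-balanced digraphs within $O(\log n)$ and proposed general digraphs as a further problem. To my knowledge, $O(\log n)$ has remained the best deterministic polynomial-time guarantee for non-reversible chains.

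No function of the commute metric can improve on this. The directed cycle and the complete graph both have a uniform commute metric of order $n$, but their cover times have orders $n$ and $n\log n$.

### New results

**Theorem 1.** *There are a universal constant $K$ and a deterministic polynomial-time algorithm which, given any irreducible Markov chain with rational transition probabilities, outputs $\ell$ with $t_{\rm cov}\le\ell\le2K\,t_{\rm cov}$.*

The lower bounds in the proof come from a game. An adversary deletes the states one at a time, beginning with $x$. The order is chosen in advance and revealed gradually. An evader starts at $x$. Whenever its current state $y$ is deleted and other states remain, it moves to an undeleted state $y'$ and pays $H(y,y')$. It makes no other moves.

**Theorem 2.** *Let $F(x)=E_x\max_y\tau_y$.*

1. *Some randomized evader has expected cost exactly $F(x)$ against every order.*
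2. *Every evader has expected cost $F(x)$ against the order in which the chain first visits the states.*
3. *If two irreducible chains on $V$ satisfy $H\le H'$ entrywise, then $F(x)\le F'(x)$ for every $x$.*

Part 3 is an exact analogue of the Sudakov–Fernique inequality. For reversible chains, a comparison up to a constant factor was known [3].

### Method and conventions

The algorithm recurses over balls. Each level loses a constant factor in its upper bound, but its lower bound gains an arbitrarily large constant factor, so errors do not accumulate. Section 4 obtains this gain when $\gamma_2$ is large. The remaining obstruction consists of sets that the chain traverses in a nearly deterministic order. These are treated in Sections 5 and 6.

We use local-time chaining as in [7, 8], a union bound along a path in the spirit of [6], weighted second moments as in [9], and boosting [5].

The letters $C,c$ denote positive absolute constants. Three further constants $D$, $1/\eta$, $K$ are powers of two, chosen sufficiently large in that order. The constants $C,c$ never depend on them. We make no attempt to optimize $K$.

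We work in continuous time, with generator $Q$ and stationary law $\pi$. Taking $Q=P-I$ preserves expected hitting and cover times.

Write $\gamma(Z)=\gamma_2(Z,\sqrt\kappa)^2$. Explicitly,

$$\sqrt{\gamma(Z)}=\inf\max_{z\in Z}\sum_{k\ge0}2^{k/2}\sqrt{\operatorname{diam}\mathcal A_k(z)},$$

where the infimum is over refining partitions with $|\mathcal A_0|=1$ and $|\mathcal A_k|\le2^{2^k}$. It follows from the definition that $\gamma(Z)\le C\operatorname{diam}(Z)\log|Z|$, and that an $s$-separated subset of $Z$ has at most $e^{C\gamma(Z)/s}$ points.

We quote two results about finite metric spaces.

**(A)** The number $\gamma(Z)$ can be approximated within an absolute factor in deterministic polynomial time [3, Theorem 1.5].

**(T)** There is a tree of nested subsets of $Z$, with singleton leaves, having the following properties. Each internal node $v$ has a scale $s_v$ and $N_v\ge2$ children. The children have mutual distances at least $s_v$ and diameters at most $10^{-5}s_v$, and $\operatorname{diam}v\le Cs_v$. Along every branch,

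$$\sum_v\sqrt{s_v\log N_v}\ge c\sqrt{\gamma(Z)}.$$

Statement (T) is the tree form of Talagrand's partitioning theorem [12, Theorem 1.3.1]. Indeed, the best minimal branch sum among such trees inside a set is a monotone functional. It dominates $c\sqrt{\operatorname{diam}}$, and it satisfies the growth condition because trees can be joined at a new root.

## 2. Proof of Theorem 2

For nonempty $U\subset V$, put

$$F_U(x)=E_x\max_{y\in U}\tau_y,\qquad \mu_U(y)=\pi(y)\bigl(1+QF_U(y)\bigr).$$

Then $\mu_U$ vanishes off $U$ and has total mass $1$. If $y\in U$ and $|U|\ge2$, then $F_U(y)=F_{U\setminus y}(y)$ and $1+QF_{U\setminus y}(y)=0$. Hence

$$\mu_U(y)=\pi(y)\sum_{w\ne y}Q(y,w)\,E_w\Bigl(\tau_y-\max_{u\in U\setminus y}\tau_u\Bigr)^+ .$$

Thus $\mu_U$ is a probability measure, and $\mu_{U\setminus x}(y)\ge\mu_U(y)$ for $y\in U\setminus x$. (For undirected graphs, the weights $\mu_V$ also appear in [1].)

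Since $QH(\cdot,y)=-1+\mathbf 1_y/\pi(y)$ and harmonic functions are constant, there is a number $c_U$ with

$$F_U(x)=c_U+\sum_y\mu_U(y)H(x,y).$$

For singletons, $c_U=0$. For $x\in U$ with $|U|\ge2$, the identity $F_U(x)=F_{U\setminus x}(x)$ gives

$$c_U-c_{U\setminus x}=\sum_{y\ne x}\bigl(\mu_{U\setminus x}(y)-\mu_U(y)\bigr)H(x,y).\tag{1}$$

Suppose the undeleted set is $U$ and the evader's position has law $\mu_U$. If its state $x$ is deleted, let it move to $y$ with probability $(\mu_{U\setminus x}(y)-\mu_U(y))/\mu_U(x)$. After the deletion of $x$, its position has law $\mu_{U\setminus x}$. By (1), its total expected cost is $c_U$ for every deletion order. For part 1, make the first move according to $\mu_{V\setminus x}$ and then use this rule. The cost is $F_{V\setminus x}(x)=F(x)$.

For part 2, a move $y\to y'$ occurs at time $\tau_y$, and $H(y,y')$ is the conditional expectation of $\tau_{y'}-\tau_y$. These increments sum to the cover time.

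For part 3, play the optimal evader of the second chain against the first-visit order of the first chain. Its expected $H$-cost is $F(x)$, and its expected $H'$-cost is $F'(x)$. ∎

## 3. Tools

The function $\operatorname{cov}$ is monotone, and $\operatorname{diam}U\le2\operatorname{cov}(U)$.

The *Kron reduction* to $W\subset V$ is the chain on $W$ that waits at $x$ for an exponential time of mean $E_x\tau_{W\setminus x}$, and then jumps according to the hitting law of $W\setminus x$. Up to row scaling, its generator is the Schur complement used in [11]. It preserves $H$ on $W$ and $\operatorname{cov}$ on subsets of $W$.

The strong Markov property gives, for any initial law $\nu$,

$$H(x,y)\ge P_x(\tau_A<\tau_y)\min_{a\in A}H(a,y),\tag{2}$$

$$\kappa(y,z)\,P_\nu(\tau_z<\tau_y)=E_\nu\tau_y+H(y,z)-E_\nu\tau_z.\tag{3}$$

### 3.1. Precedence

Let $f(x)=E_\pi\tau_x$. A star denotes time reversal. The fundamental-matrix formulas for hitting times [2, Chapter 2] give $f^*=f$ and $H^*(y,x)=H(x,y)+f(x)-f(y)$. By (3), the latter equals $\kappa(x,y)P_\pi(\tau_y<\tau_x)$. Define

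$$\delta(x,y)=H(x,y)+H^*(y,x)=2H(x,y)+f(x)-f(y),\qquad \rho(x,y)=E_\pi|\tau_x-\tau_y|.$$

Then $\delta$ satisfies the triangle inequality, and $\delta(x,y)+\delta(y,x)=2\kappa(x,y)$. The metric $\rho$ satisfies

$$\rho(x,y)\le\min\{\delta(x,y),\delta(y,x)\}\le2\rho(x,y).\tag{4}$$

To see this, put $\alpha=H(x,y)/\kappa(x,y)$ and $p=P_\pi(\tau_y<\tau_x)$. Then $\delta/\kappa=\alpha+p$ and $\rho/\kappa=\alpha+p-2\alpha p$, and we may assume $\alpha+p\le1$.

Time reversal preserves $\kappa$ and transposes $\delta$. It also preserves the law of the cover time from stationarity, so

$$t_{\rm cov}^*\le t_{\rm cov}+\operatorname{diam}V\le3t_{\rm cov}.\tag{5}$$

For $x\ne y$, write $x\prec y$ if $\delta(x,y)\le\kappa(x,y)/20$. This implies $P_\pi(\tau_x<\tau_y)\ge0.95$ and $H(y,x)\ge0.95\,\kappa(x,y)$. In particular, $\prec$ has no cycles of length two or three. A set of pairwise comparable points is therefore linearly ordered.

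**Lemma 3.** *Suppose $g\prec y$, and either $x\prec g$ or $\kappa(x,g)\le\kappa(g,y)/3$. Then $H(g,y)\le2H(x,y)$.*

*Proof.* In the first case, $P_x(\tau_g<\tau_y)\ge P_\pi(\tau_x<\tau_g<\tau_y)\ge0.9$. In the second, $P_x(\tau_y<\tau_g)\le H(x,g)/H(y,g)\le1/2$. Apply (2). ∎

### 3.2. Lower bounds

A *pass* through $U$ is a random finite sequence of points of $U$, generated step by step. It need not be a path of the chain.

**Lemma 4.** *Suppose that each point of $U$ appears in a pass with probability at least $1/2$. Suppose that, whenever the current point is $x$, each $y\ne x$ has conditional probability at most $\delta(x,y)/a$ of not appearing later in the pass. If $k$ independent passes fail to cover $U$ with probability at least $p$, then*

$$\operatorname{cov}(U)\ge a(pk-2)/6.$$

*Proof.* Concatenate independent passes and delete each point at its first appearance. The number $N$ of passes needed satisfies $EN\ge pk$.

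Play the evader of Section 2 with initial law $\mu_U$. The terms involving $f$ telescope, and $f(x)-f(y)\le H(y,x)$. So its expected total $\delta$-cost is at most $2c_U+\operatorname{cov}(U)\le3\operatorname{cov}(U)$.

In expectation, the evader is hit in at least $EN/2-1$ passes other than the last. In each such pass, its final move is to a point that does not appear later in that pass. A move $x\to y$ has this property with conditional probability at most $\delta(x,y)/a$. Hence $EN/2-1\le3\operatorname{cov}(U)/a$. ∎

**Lemma 5.** *Consider $k$ independent, identically distributed runs of a chain on $S$, each ending at a possibly randomized stopping time of mean at most $t$. They cover $S$ with probability at most $k(t+\operatorname{diam}S)/\operatorname{cov}(S)$.*

*Proof.* Let $p$ be this probability. Repeated runs cover $S$ after at most $k/p$ runs on average. Embed them in one trajectory by travelling, before each run, to an independent sample of its initial law. Wald's identity gives $\operatorname{cov}(S)\le(k/p)(t+\operatorname{diam}S)$. ∎

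### 3.3. Upper bounds

Let $L^z_t$ be the time spent at $z$ up to time $t$, divided by $\pi(z)$. If $\sigma$ is an integrable stopping time with $X_0=X_\sigma=z$, then $E_zL^z_\sigma=E_z\sigma$ [2, Chapter 2]. In particular, $E_zL^z_{\tau_y}=\kappa(z,y)$.

**Lemma 6.** *Let $z\in U$ and $\operatorname{diam}U\le r$. From any starting state, the probability that $U$ is still uncovered when $L^z$ reaches $q$ is at most*

$$\exp\bigl(1+\operatorname{cov}(U)/r-q/(2r)\bigr).$$

*Proof.* We may start at $z$ and watch the chain only while it is in $U$. Let $G(x,U')$ be the expected local time at $z$ needed to cover $U'$ from $x$, and let $g(U')=\min_{x\in U}G(x,U')$. Then $0\le G-g\le r$, because $E_xL^z_{\tau_y}\le r$ for $x,y\in U$.

Evaluate $G$ and $g$ at the current state and uncovered set, and consider

$$\Phi=\exp\Bigl(\frac{L^z}{2r}+\frac gr\Bigr)\Bigl(1+\frac{G-g}{r}\Bigr).$$

With the uncovered set held fixed, $L^z+G$ has zero drift. Since the last factor is at most $2$, the drift of $\Phi$ is nonpositive. Removing the current state from the uncovered set preserves $G$ and decreases $g$, which decreases $\Phi$.

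So $\Phi$ is a supermartingale until the cover time. Its initial value is at most $e^{G(z,U)/r}$, and $G(z,U)\le\operatorname{cov}(U)+r$ by the identity above. Apply Markov's inequality. ∎

**Lemma 7.** *Suppose $\gamma(Z)\le\ell$. Let the sets $A_i$ each meet $Z$ and satisfy $\operatorname{cov}(A_i)\le\ell$, $\operatorname{diam}A_i\le s_i\le\ell$ and $\sum_ie^{-\ell/s_i}\le1$. Then $\operatorname{cov}(\bigcup_iA_i)\le C\ell$.*

*In particular, for any $N$ sets inside a set of diameter $s$,*

$$\operatorname{cov}\Bigl(\bigcup_iA_i\Bigr)\le C\bigl(\max_i\operatorname{cov}(A_i)+s\log N\bigr).\tag{6}$$

*Proof.* During local time $t$ at $x$, the local time gained at $y$ is a sum of Poisson$(t/\kappa)$ independent exponentials of mean $\kappa=\kappa(x,y)$. By Chernoff's bound, it is below $t'\le t$ with probability at most $\exp(-(\sqrt t-\sqrt{t'})^2/\kappa)$.

Take partitions attaining $\gamma(Z)$ and a representative in each cell. Start at the root representative and run until its local time is $t_0=400\ell$. This takes expected time $400\ell$. Define thresholds down each branch by

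$$\sqrt{t_{k+1}}=\sqrt{t_k}-4\cdot2^{k/2}\sqrt{\operatorname{diam}\mathcal A_k(z)}.$$

The probability that some representative misses its threshold while its parent does not is at most $\sum_k2^{2^{k+1}}e^{-16\cdot2^k}<0.1$. Otherwise every $z\in Z$ has $L^z\ge100\ell$.

By Lemma 6, the probability that this holds and some $A_i$ is uncovered is at most $\sum_ie^{-48\ell/s_i}<0.1$. Repeat the trial until it succeeds. ∎

## 4. Amplifying lower bounds

**Proposition 8.** *For every $\lambda\ge1$ there are $R,\Gamma$ with the following property. Let $S_z\ni z$, for $z\in Z$, satisfy $\operatorname{cov}(S_z)\ge q>0$, and suppose $\kappa(z,z')\ge R\operatorname{diam}S_z$ whenever $z\ne z'$. If $\gamma(Z)\ge\Gamma q$, then $\operatorname{cov}(\bigcup_zS_z)\ge\lambda q$.*

*Proof.* We may assume $\operatorname{diam}Z\le2\lambda q$. Put $\ell_0=10^6\lambda q$. We choose $R$ large and then $\Gamma$ large.

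**Pruning.** Take the tree from (T), and replace each node by the union of the sets $S_z$ at its leaves. If $z$ lies below $v$, then $\operatorname{diam}S_z\le Cs_v/R$. The children of $v$ therefore still have diameters at most $3\cdot10^{-5}s_v$ and mutual distances at least $0.99s_v$.

Choose a representative in each child. Either at least $\sqrt{N_v}$ representatives are $s_v/1000$-separated in $\rho$, or at least $\sqrt{N_v}$ lie in a $\rho$-ball of that radius. Keep only those children, and let $N_v$ denote their number. Branch sums lose at most a factor $\sqrt2$. By (4), each node is now of one of two kinds.

- At an *unordered* node, $\delta(x,y)\ge s_v/2000$ whenever $x,y$ lie in different children. List the children arbitrarily.
- At an *ordered* node, the children can be listed so that $x\prec y$ whenever the child of $x$ is earlier than the child of $y$.

If some node has $s_v\log N_v\ge\ell_0\log R$, keep only that node and one leaf from each of its children. Call this the *star case*. Otherwise, replace every node with $N_v<N_0$ by one of its children, where $N_0$ is a large absolute constant. Since the scales decrease geometrically, all branch sums remain at least $c\sqrt{\Gamma q}-C\sqrt{\lambda q}$.

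Give a leaf $z$ with parent $v$ the scale $s_z=s_v/\sqrt R$. Then $s_z\ge2\operatorname{diam}S_z$.

**Passes.** A pass through an internal node $v$ treats its children in order. At a child $w$ it makes independent passes through $w$, stopping after each with probability $s_w/s_v$.

A pass through a leaf $z$ runs the Kron reduction to $S_z$ for an exponential time of mean $s_z$. To specify its initial law, let $u$ be the lowest ordered ancestor at which $z$ is not in the first child. Choose $g$ in the immediately preceding child of $u$, and use the hitting law of $S_z$ from $g$. If there is no such $u$, start at $z$.

Every pass through a node visits each of its points with probability at least $1/2$.

Suppose the current point is $x$, let $y\ne x$, and let $v$ be the lowest node containing both. We claim that the rest of the current pass through $v$ misses $y$ with probability at most $2000\,\delta(x,y)/s_v$.

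If $v$ is a leaf, the probability is at most $H(x,y)/s_v$. If $v$ is unordered, or if $y$ lies in an earlier child, the claimed bound is at least $1$. In the remaining case, let $y\in S_z$. The point $g$ attached to $z$ exists, and Lemma 3 gives $H(g,y)\le2H(x,y)$. Each leaf pass misses $y$ with probability at most $\min\{1/2,H(g,y)/s_z\}$. The number of these leaf passes is geometric on $\{1,2,\dots\}$ with parameter $s_z/s_v$. So all of them miss $y$ with probability at most $2H(g,y)/s_v$. This proves the claim.

Let $s$ be the root scale. The number of further passes through $v$ in the current root pass is geometric on $\{0,1,\dots\}$ with parameter $s_v/s$. Independently of the current pass, they all miss $y$ with probability at most $2s_v/s$. Thus Lemma 4 applies with $a=s/4000$. As $s\le2\lambda q$, it suffices to show that $k=\lfloor\ell_0/s\rfloor$ root passes fail to cover with probability at least $1/2$.

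**Survival.** By Lemma 5, any number of passes up to $q/(4s_z)$ fails to cover the leaf $z$ with probability at least $1/2$.

In the star case, each leaf independently receives exactly $k$ passes with probability $R^{-k/2}$. Moreover $ks_z\le\ell_0/\sqrt R\le q/4$. There are at least $R^k$ leaves, so one survives with probability at least $1/2$.

In the other case, we use the following estimate. For independent geometric variables $G_i\ge1$ with parameter $p\le1/100$, and $0\le\beta\le1/2$,

$$P\Bigl(p\sum_{i\le k}G_i\le(1-\beta)k\Bigr)\ge ce^{-Ck\beta^2}.\tag{7}$$

Indeed, changing the parameter to $p/(1-\beta)$ costs relative entropy at most $Ck\beta^2$. Under the new law, the event says that the sum is at most its mean. This has probability at least $c$, because the normalized fourth moment is bounded. The entropy inequality gives (7).

Put $\beta_v=c'\sqrt{s_v\log N_v/(\ell_0\log R)}$, with $c'$ a small absolute constant. Label the root by $\ell_0$, and each child $w$ of $v$ by $\ell_w=(1-\beta_v)\ell_v$. For large $\Gamma$, all leaf labels are at most $q/4$.

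We show, from the leaves upward, that any number of passes up to $\ell_v/s_v$ fails to cover $v$ with probability at least $1/2$. By (7), each child $w$ independently receives at most $\ell_w/s_w$ passes with probability at least $cN_v^{-1/2}$. It then survives with probability at least $1/2$. Since $N_v\ge N_0$, the induction closes. ∎

## 5. Ordered systems

In this section the chain has state space $W$, with $\operatorname{diam}W\le1$, and $m$ is a large integer. Put $r_0=\varepsilon_0=1$ and, for $j\ge1$,

$$r_j=\eta^{2^{j-1}},\qquad\theta_j=2^{-2^j},\qquad\varepsilon_j=\theta_j^m.$$

A *block* is a run of the chain for an independent exponential time $T$ of mean $1$. Since $P_x(T<\tau_A)=E_x(T\wedge\tau_A)$ and $H\le1$,

$$\tfrac12E_x\tau_A\le P_x(\text{the block misses }A)\le E_x\tau_A.\tag{8}$$

An *ordered system* is a linearly ordered set $Y\subset W$, with integers $J(z)\ge1$, such that for all $x<z$ in $Y$,

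$$\kappa(x,z)>\max\{r_{J(x)},r_{J(z)}\},\qquad\delta(x,z)\le\min\{\eta\,\kappa(x,z)^2,\ 2r_3\}.\tag{9}$$

Reversing both time and the order gives another ordered system.

Put $S_z=B(z,r_{J(z)}/1000)$. If $x<z$, $u\in S_x$ and $v\in S_z$, then $u\prec v$ and $\kappa(u,v)/\kappa(x,z)\in[0.99,1.01]$.

Fix a probability measure $\mu$ on $Y$, and define

$$I(z,t)=\{x\in Y:x\le z,\ H(x,z)\le t\},\qquad w(z,t)=\max_{j\ge0:\ r_j\ge t}\frac{\mu\bigl(I(z,t)\cap B(z,r_j)\bigr)}{\varepsilon_j}.$$

A *schedule above $r$* for a function $\varphi$ is a sequence of powers of two $\eta\ge t_1\ge\dots\ge t_m>r$ such that

$$\varphi(t_i)\le t_i\,(t_1\cdots t_{i-1})^{1/4}\qquad(1\le i\le m).$$

Informally, $t_i$ is the scale at which the $i$th block can skip a point. Choosing each $t_i$ as large as possible decides whether a schedule exists, since this greedy sequence dominates every schedule term by term.

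Let $j^*(z)$ be the least $j\in[1,J(z)]$ with $\mu(B(z,r_j))\ge\varepsilon_j$. Call $z$

- *thin* if there is no such $j$;
- *exposed* if it is not thin and $w(z,\cdot)$ has a schedule above $r_{j^*(z)}$;
- *safe* otherwise.

### 5.1. Safe points are covered quickly

Let $N=1000m$, and start all blocks at $o=\min Y$. The *closest approach* of a block to $z$ is $e(z)=\min_{t\le T}H(X_t,z)$. For $z\in Y$ we have $e(z)\le\eta$, and (8) gives $P(0<e(z)\le t)\le t$.

**Lemma 9.** *Let $\nu$ be a fixed measure on $Y$ of mass at most $2$. With probability at least $0.99$, $N$ independent blocks have the following property for all $z\in Y$ and $r>0$. If $\nu(I(z,\cdot))$ has no schedule above $r$, then at least $N/2$ blocks have $e(z)\le8r$.*

*Proof.* Let $t_1(z),t_2(z),\dots$ be the greedy sequence for $\nu(I(z,\cdot))$, with no lower cutoff. If no choice is possible, put $t_i(z)=0$ and stop.

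Fix $i\le m$ and a positive prefix $(t_1,\dots,t_{i-1})$, and put $\Pi=(t_1\cdots t_{i-1})^{1/4}$. Every $z$ with this prefix satisfies $\nu(I(z,t))>t\Pi$ for all powers of two $t\in(t_i(z),\eta]$.

Scan the points with this prefix in increasing order. Keep the first, and give it weight $b(z)=1$. Thereafter keep $z$ if $b(z):=H(z^-,z)>8t_i(z)$, where $z^-$ is the last kept point. Call the resulting set a *level-$i$ net*.

For a kept point $z$ other than the first, choose a power of two $t\in(b(z)/8,b(z)/4]$. Lemma 3 gives $I(z,t)\subset(z^-,z]$. These intervals are disjoint, so

$$\sum_{z\text{ kept}}b(z)\le17/\Pi.\tag{10}$$

We bound the probability that, for some $i$, a point of a level-$i$ net is missed by at least $N/4+2i$ blocks. Take $i$ minimal, and let $z$ be the first such point of its net. Some block misses $z$ and, if $z^-$ exists, visits $z^-$. For a specified block, this has probability at most $b(z)$.

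For each $h<i$, some level-$h$ net point $x$ has $H(x,z)\le8t_h$. By minimality, fewer than $N/4+2h$ blocks have $e(z)>8t_h$. Among the other blocks missing $z$, at least $i-h$ therefore have $e(z)\le8t_h$.

Give a block the weight $e(z)^{-1/2}$ if it misses $z$, and the weight $1$ otherwise. This weight has mean at most $3$. We have just shown that the product of the weights of the other blocks is at least

$$\eta^{-(N/4+i)/2}\prod_{h<i}(8t_h)^{-1/2}.$$

By independence, Markov's inequality and (10), the probability in question is at most

$$\sum_{i\ge1}\ \sum_{\text{prefixes}}\frac{17N}{\Pi}\,3^N\eta^{N/8}(8\eta)^{i/2}\,\Pi^2\le17N(3\eta^{1/8})^N\le0.01.$$

Here we used $\sum_tt^{1/4}\le1$, where the sum is over powers of two $t\le\eta$.

Finally, if $z$ has no schedule above $r$, then $t_i(z)\le r$ for some $i\le m$. Off the bad event, fewer than $N/4+2m\le N/2$ blocks have $e(z)>8r$. ∎

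**Proposition 10.** *Suppose $\operatorname{cov}(B(z,4r_j))\le m\theta_j$ for all $z\in Y$ and $1\le j\le J(z)$. Then*

$$\operatorname{cov}\Bigl(\bigcup_{z\text{ safe}}B(z,r_{J(z)})\Bigr)\le Cm.$$

*Proof.* A *group* consists of $N$ consecutive blocks, each followed by a return to $o$. Its expected duration is at most $2N$. We show that two independent groups cover the set with probability at least $0.9$.

For $1\le j\le J(z)$, call $z$ *$j$-poor* for a group if at least $N/2$ of its blocks have $e(z)\le10r_j$, but the group does not cover $B(z,4r_j)$. We claim that

$$P(z\text{ is }j\text{-poor})\le2\varepsilon_j^3.\tag{11}$$

By Lemma 6, the probability that the ball is uncovered although $L^z\ge4m\theta_j$ is at most $\exp(1-m\theta_j/(8r_j))\le\varepsilon_j^3$.

If instead $z$ is $j$-poor and $L^z<4m\theta_j$, then at least $N/4$ blocks have $e(z)\le10r_j$ and gain local time less than $0.016\,\theta_j$ at $z$. A block that reaches $z$ gains an exponential local time there. Its mean is at least $1$, by the identity of Section 3.3 applied to the first visit to $z$ after $T$. So each block has both properties with probability at most $10r_j+0.016\,\theta_j\le\theta_j/16$. This case has probability at most $2^N(\theta_j/16)^{N/4}\le\varepsilon_j^3$, which proves (11).

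For $x\in Y$ and $j\ge1$, fix a point $z_j(x)\in Y\cap B(x,r_j)$ with $J(z_j(x))\ge j$, whenever one exists. Each group defines a measure

$$\nu(x)=\mu(x)\Bigl(1+\sum_j\varepsilon_j^{-1}\mathbf 1\{z_j(x)\text{ exists and is }j\text{-poor}\}\Bigr).$$

By (11) and Markov's inequality, $\nu(Y)<2$ with probability at least $0.99$. Thus, with probability at least $0.9$, both measures have mass less than $2$, and each group satisfies Lemma 9 for the measure of the other group. Assume this event.

Suppose $z$ is safe and $B(z,r_{J(z)})$ is not covered. Let $j\le J(z)$, and suppose that half the blocks of a group have $e(z)\le8r_j$. For every $x\in Y\cap B(z,r_j)$, the point $z_j(x)$ exists and lies within $2r_j$ of $z$. It is therefore $j$-poor for that group. Hence that group's measure satisfies

$$\nu\ge\varepsilon_j^{-1}\mu\quad\text{on }B(z,r_j).\tag{12}$$

We prove (12) for both groups by induction on $j\le j^*(z)$. It is trivial for $j=0$. If it holds at all indices below $j$, then both measures satisfy $\nu(I(z,t))\ge w(z,t)$ for $t>r_j$. Since $z$ is safe, neither has a schedule above $r_j$. By Lemma 9, half the blocks of each group have $e(z)\le8r_j$. This gives (12) at $j$.

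At $j=j^*(z)$, every point of $Y\cap B(z,r_j)$ receives the $j$th term in the definition of $\nu$. So $\nu(Y)\ge1+\mu(B(z,r_j))/\varepsilon_j\ge2$, a contradiction. ∎

### 5.2. Correlation estimates

For $a\in Y$, put $R_a=\bigcup_{z>a}S_z$. Blocks now start at an arbitrary point $o\in Y$.

**Lemma 11.** *If $o\le a$, then with probability at least $1/2$ the block visits $a$ before any visit to $R_a$.*

*Proof.* For a power of two $u\le1$, consider the points $z>a$ with $u/2<\kappa(a,z)\le u$. If there are any, let $z^*$ be the last. For $v$ in any of their sets $S_z$, (9) gives $H(v,z^*)\le u/100$ and $H(v,a)\ge0.45u$. Thus $P_v(\tau_{z^*}<\tau_a)\ge1/3$ by (3).

The stationary chain therefore hits one of these sets before $a$ with probability at most $3P_\pi(\tau_{z^*}<\tau_a)\le3\eta u$. Summing over $u$ gives $P_\pi(\tau_o\le\tau_a<\tau_{R_a})\ge1-7\eta$. Hence $P_o(\tau_a<\tau_{R_a})\ge1-7\eta$. The block ends before $\tau_a$ with probability at most $\eta$. ∎

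For $o\le a<z$ and nonempty $U\subset S_z$, let $\mathcal E(a,U)$ be the event that the block visits $a$ before any visit to $R_a$, and misses some point of $U$. Let $p_a(U)$ be the probability that a block started at $a$ misses some point of $U$. By Lemma 11,

$$P(\mathcal E(a,U))\ge p_a(U)/2.\tag{13}$$

**Lemma 12.** *Let $o\le a'<x<a<z$ lie in $Y$, and let $U'\subset S_x$ and $U\subset S_z$ be nonempty. Then*

$$P\bigl(\mathcal E(a',U')\cap\mathcal E(a,U)\bigr)\le\frac C{\kappa(x,z)}\,P(\mathcal E(a',U'))\,P(\mathcal E(a,U)).$$

*Proof.* First consider a block started at $a$. Its *head* is the maximal initial sequence of completed excursions from $a$ that avoid $S_z$. Its *tail* is the remainder. The head and tail are independent.

Fix $y\in S_x$. The head misses $y$ only if the block ends or hits $S_z$ before completing the trip $a\to y\to a$. This has probability at most $C\kappa(x,a)/\kappa(x,z)$. Indeed, we may assume $\kappa(x,a)\le\kappa(x,z)/2$. Then $H(v,y)$ and $H(v,a)$ are at least $c\kappa(x,z)$ for $v\in S_z$, and we apply (2) and (8) to both legs of the trip.

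By (8), the whole block misses $y$ with probability at least $H(a,y)/2\ge\kappa(x,a)/3$. By independence, the tail misses $y$ with probability at least $c\kappa(x,z)$. Therefore, for every nonempty $U''\subset S_x$,

$$p_a(U'')\ge c\kappa(x,z)\,P(\text{the head misses some point of }U'').$$

Visits to $U$ depend only on the tail. So a block from $a$ fails to cover both $U''$ and $U$ with probability at most $Cp_a(U'')p_a(U)/\kappa(x,z)$.

Now start at $o$. On the intersection in the lemma, the block visits $a'$ before $R_{a'}$ and later visits $a$. Condition on such a path up to $\tau_a$, and let $U''$ be the part of $U'$ still unvisited. Apply the last bound, average, and use (13). ∎

### 5.3. Unsafe points force a large cover time

Let $M$ be an integer with $1000\le M\le c_\eta m$. Here $c_\eta\le1/8$ depends only on $\eta$, and is small enough that, for the absolute constants below,

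$$(C/r_{j+3})^M\le\varepsilon_j^{-1/2}\qquad(j\ge1).\tag{14}$$

Call $z$ *resistant* if, for every $a<z$ in $Y$, $M$ independent blocks from $a$ fail to cover $S_z$ with probability at least $(r_{J(z)+3}/10)^M$.

**Proposition 13.** *Suppose $Y'\subset Y$ has $\mu(Y')\ge1/8$, and consists either entirely of thin resistant points or entirely of exposed points. Then $\operatorname{cov}(W)\ge c\eta M$.*

*Proof.* Every $z\in Y'$ has $\mu(B(z,r_1))<\varepsilon_1$. For exposed points, this holds because there is no schedule above $r_1=\eta$.

Cut $Y'$ into consecutive pieces of mass between $2\varepsilon_1$ and $3\varepsilon_1$, discarding the remainder. Call the pieces alternately *spacers* and *targets*, beginning with a spacer. In the thin case, keep only every other point of each target, retaining at least half its mass. The targets have total mass at least $1/50$.

**The pass.** Treat the targets $\mathcal T$ in order. For each, run an independent block from the first point of the preceding spacer, and record only its visits to $\bigcup_{z\in\mathcal T}S_z$.

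Lemma 4 applies with $a=\eta/3$. Each point appears with probability at least $1/2$ by (8). For $y$ in the current target, the required bound is (8). For $y$ in a later target, it follows from (8) and Lemma 3. Finally, every spacer contains points $z<z'$ with $\kappa(z,z')>\eta$. If $y<z<z'<x$ in $Y$, then $H(z',z)\le H(x,y)+4r_3$, so $\kappa(x,y)\ge\eta/2$. Thus $\delta\ge\eta/3$ from the current point to every point of an earlier target's sets.

We will show that $M$ blocks fail to cover the sets of a target $\mathcal T$ with probability at least $\mu(\mathcal T)/2$. By independence, $M$ passes then fail with probability at least $1/200$, and Lemma 4 finishes the proof.

For each $z\in\mathcal T$ we define an event $\mathcal E_z$ on which $S_z$ is not covered. Put

$$k(x,z)=\frac{P(\mathcal E_x\cap\mathcal E_z)}{P(\mathcal E_x)P(\mathcal E_z)}.$$

By the second moment method applied to $\sum_z\mu(z)\mathbf 1_{\mathcal E_z}/P(\mathcal E_z)$, it suffices to prove

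$$\sum_{x\in\mathcal T,\ x\le z}\mu(x)k(x,z)\le1\qquad(z\in\mathcal T).\tag{15}$$

We use the following estimate. If $h\ge1$ and $\mu(B(z,r_j))<\varepsilon_j$ for $1\le j\le h$, then splitting into annuli and using (14) gives

$$\sum_{x\in\mathcal T}\mu(x)\Bigl(\frac C{\max\{\kappa(x,z),r_{h+3}\}}\Bigr)^M\le3\varepsilon_1^{1/2}+\sum_{j\ge1}\varepsilon_j^{1/2}\le\frac12.\tag{16}$$

**The thin case.** Let $a(z)$ be the predecessor of $z$ in $Y'$. Let $\mathcal E_z$ say that all $M$ blocks visit $a(z)$ before $R_{a(z)}$, and together fail to cover $S_z$. Lemma 11 and resistance give $k(z,z)\le(20/r_{J(z)+3})^M$.

For $x<z$ in $\mathcal T$, we have $x<a(z)$. Replace the blocks used by $\mathcal E_z$ with independent copies, one at a time. Given all the other blocks, each of the two events is either empty or of the form $\mathcal E(\cdot,\cdot)$. Applying Lemma 12 at each replacement gives $k(x,z)\le(C/\kappa(x,z))^M$. Now (16), with $h=J(z)$, proves (15).

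**The exposed case.** Take a schedule for $w(z,\cdot)$ above $r_{j^*(z)}$, and put $u_b=t_{\lfloor m/2\rfloor+4b}$ for $1\le b\le M$. The schedule inequality gives

$$w(z,u_b)\le\eta^{m/9}\,u_1\cdots u_b.\tag{17}$$

In particular, $\mu(I(z,u_b))<\varepsilon_1$, so $I(z,u_b)$ does not contain the preceding spacer. Let $a_b(z)$ be the last point $a<z$ of $Y'$ with $H(a,z)>u_b$. It is no earlier than the starting point of the blocks, and it is nondecreasing in $b$.

Let $\mathcal E_z$ say that block $b$ satisfies $\mathcal E(a_b(z),\{z\})$ for every $b$. Then $k(x,z)$ is a product of $M$ single-block ratios. By (8) and (13), the $b$th ratio is always at most $4/u_b$. If $x=a_b(z)$, it is zero. If $x<a_b(z)$, it is at most $C/\kappa(x,z)$ by Lemma 12.

Given $x\le z$, let $b$ be the number of indices $i$ with $a_i(z)<x$. If $b=0$ or $\kappa(x,z)\le u_b$, then every ratio is at most $C/\max\{\kappa(x,z),r_{j^*(z)}\}$. By (16), with $h=j^*(z)-1$, these points contribute at most $1/2$ to (15).

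For every other $x$, choose $j\ge0$ with $r_{j+1}<\kappa(x,z)\le r_j$. Then $r_j>u_b$ and $x\in I(z,u_b)\cap B(z,r_j)$. For given $b$ and $j$, these points have mass at most $\varepsilon_jw(z,u_b)$, and they satisfy

$$k(x,z)\le\frac{(C/r_{j+1})^M}{u_1\cdots u_b}.$$

By (14) and (17), their total contribution is at most

$$M\eta^{m/9}\sum_{j\ge0}\varepsilon_j(C/r_{j+1})^M\le M\eta^{m/9}\,2^{m+1}\le\tfrac12.$$

This proves (15). ∎

## 6. A local test

Let $J_{\max}$ be the least $j$ with $\theta_j\le1/(10n)$.

**Proposition 14.** *Let $A\subset W\subset V$, with $\operatorname{diam}W\le s$ and $B(y,16\eta s)\subset W$ for all $y\in A$. Let $m\ge K/(32D)$ be an integer. For each $y\in A$ and $1\le j\le J_{\max}$, suppose we are given an answer such that*

- *YES implies $\operatorname{cov}(B(y,4r_js))\le\theta_jms$;*
- *NO implies $\operatorname{cov}(B(y,16r_js))\ge\theta_jms/K$.*

*Suppose all answers for $j=1$ are YES. Then a deterministic polynomial-time procedure correctly asserts one of*

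$$\operatorname{cov}(A)\le Cms,\qquad\operatorname{cov}(W)\ge Dms/K.$$

*Proof.* Pass to the Kron reduction to $W$ and rescale time so that $s=1$. Compute $\delta$ and $\rho$ for this chain. If $m\ge1+\log n$, Matthews' bound gives the first assertion, so assume otherwise. Put

$$M=\bigl\lceil Dm/(K\eta^{3/2})\bigr\rceil.$$

The order in which the constants are chosen ensures $1000\le M\le c_\eta m$.

**Step 1: cells.** Choose a maximal $(r_3/2)$-separated subset of $A$ for $\rho$. Suppose it has at least $2^m$ points. Apply Lemma 4 with $a=r_3/2$ and $k=m$, to the pass that includes each point independently with probability $1/2$. This gives $\operatorname{cov}(W)\ge cr_3m\ge Dm/K$.

Otherwise, $A$ splits into at most $2^m$ cells of $\rho$-diameter at most $r_3$. By (6), it suffices to treat each cell separately.

**Step 2: an ordered system.** For $y$ in the cell, let $J(y)$ be the least $j\ge1$ for which one of the following holds:

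- (a) $j=J_{\max}$;
- (b) the answer for $(y,j+1)$ is NO;
- (c) some $x\in B(y,r_j/1000)$ has $\rho(x,y)>r_{j+3}$.

Scan the cell in increasing order of $J$. Put $y$ into $Y$ unless it lies in $B(z,r_{J(z)})$ for some $z$ already chosen. These balls cover the cell, and the separation condition in (9) holds.

For distinct $z,z'\in Y$, let $j\ge0$ be least with $\kappa(z,z')>r_{j+1}/1000$. If $j\ge1$, then $j<J(z)$, so (c) fails at $j$. If $j=0$, use the $\rho$-diameter of the cell. In both cases,

$$\rho(z,z')\le r_{j+3}\le10^6\eta^2\kappa(z,z')^2.$$

By (4), the relation $\prec$ makes $Y$ an ordered system. The hypothesis of Proposition 10 holds by the definition of $J$.

**Step 3: resistance.** We show that if (b) or (c) holds at $J=J(z)$, then $z$ is resistant for the chain or for its reversal.

In case (c), label the two points $u,v\in S_z$ so that $P_\pi(\tau_u<\tau_v)\ge1/2$, and write $\rho=\rho(u,v)$. Suppose first that $H(u,v)\ge\rho/2$. For $a<z$ we have $a\prec u$, so $P_a(\tau_u<\tau_v)\ge0.45$ and $H(a,u)\le0.05$. A block from $a$ therefore reaches $u$ before $v$ with probability at least $0.4$. By (8), it misses $v$ with probability at least $\rho/10$. So $z$ is resistant.

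If $H(u,v)<\rho/2$, then $H^*(v,u)\ge\rho/2$ by (4). Also $P^*_\pi(\tau_u<\tau_v)=H(u,v)/\kappa(u,v)\le1/2$. The same argument applies to the reversed system, with $u$ and $v$ exchanged.

In case (b), put $S=B(z,16r_{J+1})\subset S_z$ and $d=32r_{J+1}$. A block from $a<z$ reaches $S$ with probability at least $1/2$. Given that it does, list its visits to $S$, omitting immediate repetitions. This list is an initial part of a path of the Kron reduction to $S$. By (8), it ends at a current state $x$ with probability $p(x)\in[h(x)/2,h(x)]$, where $h(x)=E_x\tau_{S\setminus x}\le d$.

Shorten the list by tossing an extra coin at each state, which ends the list with probability $p(x)/d$. Every possible list becomes at most $2/d$ times as likely. A path of the Kron reduction stopped by the extra coins alone has expected duration

$$E\sum_ih(x_i)\le2d\,E\sum_i\frac{p(x_i)}d=2d.$$

A shortened list is an initial part of such a path. By Lemma 5, $M$ shortened lists cover $S$ with probability at most

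$$\frac{3MdK}{m\theta_{J+1}}\le CD\sqrt\eta\le\frac12,$$

where we used $r_j/\theta_j\le16\eta^2$ for $j\ge2$. So $M$ blocks fail to cover $S$ with probability at least $\frac12(d/4)^M$, and $z$ is resistant.

**Step 4: boosting.** Given a probability measure $\mu$ on $Y$, compute its safe points. Suppose they have mass less than $1/2$. Thin points with $J=J_{\max}$ have total mass at most $1/10$. By Step 3, one of three sets has mass at least $1/8$: the exposed points, the thin resistant points, or the thin points that are resistant for the reversal. Proposition 13 and (5) then give

$$\operatorname{cov}(W)\ge c\eta M\ge Dm/K.$$

Now give every point of $Y$ weight $1$, and perform $t=\lceil13\log_2n\rceil$ rounds. In each round, take $\mu$ proportional to the weights. If the safe mass is below $1/2$, stop with the second assertion. Otherwise halve the weights of the safe points.

If all rounds finish, the total weight is at most $n(3/4)^t$. Hence every point was safe in at least $t/3$ rounds. Let $A_i$ be the set covered by Proposition 10 in round $i$. Each point of the cell lies in at least $t/3$ of these sets. Along any trajectory, the time to cover the cell is therefore at most $3/t$ times the sum of the times to cover the $A_i$. Taking expectations gives the bound $Cm$.

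Since $m$ and $2^{J_{\max}}$ are $O(\log n)$, all thresholds have polynomial bit length. Schedule inequalities can be checked exactly by taking fourth powers. The remaining computations are rational linear algebra. ∎

## 7. Proof of Theorem 1

For $x\in V$ and powers of two $r,\ell$, we define a procedure $\mathrm{Test}(x,r,\ell)$ with the guarantees

$$\text{YES}\ \Rightarrow\ \operatorname{cov}(B(x,r))\le\ell,\qquad\text{NO}\ \Rightarrow\ \operatorname{cov}(B(x,4r))\ge\ell/K.\tag{18}$$

All recursive calls have radius at most $r/2$, so we may assume (18) for them. Put $U=B(x,r)$ and $\ell'=\ell/D$.

**1. Easy cases.** If $U=\{x\}$, answer YES. Otherwise, if $U=B(x,r/2)$, return $\mathrm{Test}(x,r/2,\ell)$. In the remaining case $\operatorname{cov}(U)\ge r/4$, so answer NO if $r\ge4\ell/K$. From now on, $r<4\ell/K$.

**2. Local scales.** For $y\in U$, let $s(y)$ be the largest power of two $s\le8r$ for which $\mathrm{Test}(y,4\eta s,\ell'/4)$ answers YES. It exists because small balls are singletons. If $s(y)<8r$, the call at $2s(y)$ answered NO. Thus

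$$S_y=B(y,32\eta s(y))\quad\text{satisfies}\quad\operatorname{cov}(S_y)\ge q:=\ell'/(4K).$$

**3. The chaining test.** Scan the points with $s(y)<8r$ in increasing order of $s(y)$. Add $y$ to a set $Z$ if its distance from every point already chosen exceeds $s(y)/16$. Distinct points of $Z$ satisfy

$$\kappa(z,z')\ge\operatorname{diam}(S_z)/(1024\eta).$$

By (A), we can certify either $\gamma(Z)\le\ell'$ or $\gamma(Z)\ge c\ell'=4cKq$. In the second case, apply Proposition 8 with $\lambda=4D$. Its hypotheses hold for our choices of $\eta$ and $K$. It gives $\operatorname{cov}(B(x,4r))\ge4Dq=\ell/K$, so answer NO. Otherwise continue, knowing that $\gamma(Z)\le\ell'$. If $Z$ is empty, skip this test.

**4. The local tests.** For each value $s<8r$ taken by $s(\cdot)$, choose a maximal $s/8$-separated subset $Z_s$ of $Z$. For $z\in Z_s$, put

$$A_{z,s}=\{y\in U:s(y)=s,\ \kappa(y,z)\le s/4\},\qquad W_{z,s}=B(z,s/2).$$

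For $s=8r$, use the single pair $A_*=\{y\in U:s(y)=8r\}$ and $W_*=B(x,4r)$. The sets $A$ cover $U$, and all the sets $W$ lie in $B(x,4r)$.

Apply Proposition 14 to each pair, with $m=\ell'/s\ge K/(32D)$ and with the answers $\mathrm{Test}(y,4r_js,\theta_j\ell')$. The answers for $j=1$ are YES by the definition of $s(y)$. If any local test asserts $\operatorname{cov}(W)\ge Dms/K=\ell/K$, answer NO.

**5. Acceptance.** Otherwise every set $A$ has cover time at most $C\ell'$. Since $\gamma(Z)\le\ell'$, we have $|Z_s|\le e^{C\ell'/s}$. The scales $s$ are distinct powers of two, all at most $\ell'$. So Lemma 7 applies to the sets $A_{z,s}\cup\{z\}$, with a sufficiently large absolute multiple of $\ell'$ as its parameter. Adding $A_*$ by (6), we obtain

$$\operatorname{cov}(U)\le C\ell'.$$

This constant $C$ does not depend on $D$, $\eta$ or $K$. Choose $D\ge C$ and answer YES. This proves (18).

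**Output and running time.** Fix $x$, and let $r$ be the least power of two with $r\ge\operatorname{diam}V$. Start with the largest power of two $\ell<\max H$, where the answer must be NO. Double $\ell$ until the answer is YES. By (18), the final value satisfies $t_{\rm cov}\le\ell\le2Kt_{\rm cov}$.

Store the answer to every call. The parameters $r$ and $\ell$ never increase along the recursion. A call that does not end at the singleton check has $r\ge\min_{u\ne v}\kappa(u,v)$, and a call that gets past Step 1 has $\ell>Kr/4$. All hitting times have polynomial bit length. Hence only polynomially many triples $(x,r,\ell)$ occur, and each requires polynomial work. ∎

By Kron reduction, the same algorithm approximates $\operatorname{cov}(U)$ within the same factor for any prescribed set $U$ of states.
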